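\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cb}{\overline{\mathbb{C}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}
\title[Ahlfors' theory for holomorphic curves]{\textbf{Ahlfors' second fundamental theorem for holomorphic curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The second fundamental theorem of Ahlfors bounds the area of a covering surface of the sphere by the number of its islands and the length of its boundary. We extend it to every dimension. For $q>2n$ hyperplanes $H_j$ in general position in $\PP^n$ and $\eps>0$, there are $\delta,h>0$ such that every holomorphic mapping $f$ of a compact bordered Riemann surface $\Sigma$ into $\PP^n$ satisfies
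\[
(q-2n-\eps)A(f,\Sigma)\le \sum_{j=1}^q \nn^{[n]}_\delta(f,H_j)+h\bigl(L(f,\partial\Sigma)+\max\{0,-\chi(\Sigma)\}\bigr).
\]
Here $\nn^{[n]}_\delta$ counts the islands over the $\delta$-neighborhood of $H_j$, each at most $n$ times. The number $q-2n$ is the best possible.

This follows from a general equivalence. For hypersurface sections of any projective variety, a defect relation holds for all entire curves if and only if the corresponding area--length inequality holds, up to $\eps$, for all compact surfaces. Consequently every such defect relation implies a version with truncated multiplicities, and a height inequality for algebraic curves.
\end{abstract}

\subjclass[2020]{32H30, 30D35, 32Q45}
\maketitle

\section{Introduction}\label{intro}

We give $\PP^n$ the Fubini--Study metric in which a line has area $1$, and denote its K\"ahler form by $\omega$. We write $\Delta(x,r)$ for the disk $|z-x|<r$, and $\Delta=\Delta(0,1)$. A \emph{surface} is a compact connected Riemann surface $\Sigma$, with or without boundary, and
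\[
\rho^+(\Sigma)=\max\{0,-\chi(\Sigma)\}.
\]
Mappings of $\Sigma$ are always $C^1$ up to the boundary. For a holomorphic mapping $f:\Sigma\to\PP^n$, the area and the boundary length, counted with multiplicities, are
\[
A(f,\Sigma)=\int_\Sigma f^*\omega,\qquad L(f,\partial\Sigma)=\operatorname{length}(f|_{\partial\Sigma}).
\]

Let $D$ be the hypersurface defined by a form $Q$ of degree $d$, and put $s_D(x)=|Q(x)|/\|x\|^d$. A \emph{$\delta$-island} of $f$ over $D$ is a component $I$ of $\{s_D\circ f<\delta\}$ whose closure does not meet $\partial\Sigma$. Its \emph{multiplicity} $m(I)$ is the intersection number of $f|_I$ with $D$. When $f$ is holomorphic and $f(\Sigma)\not\subset D$, this is the number of zeros of $Q(f)$ in $I$. Only finitely many islands meet the compact set $f^{-1}(D)$. For $1\le M\le\infty$ we put
\[
\langle m\rangle_M=\min\{\max\{m,0\},M\},\qquad
\nn_\delta^{[M]}(f,D)=\sum_I\langle m(I)\rangle_M .
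\]
The function $\langle\cdot\rangle_M$ is nondecreasing and subadditive on $\mathbb Z$. Hence, for holomorphic $f$, the number $\nn_\delta^{[M]}(f,D)$ does not exceed the number of zeros of $Q(f)$, each counted at most $M$ times.

For $n=1$, distinct points $a_1,\dots,a_q$ and small $\delta$, the second fundamental theorem of Ahlfors (\cite{Ah}, \cite{Ha}) gives a constant $h$, independent of $f$, with
\begin{equation}\label{ahl}
(q-2)A(f,\overline\Delta)\le\sum_{j=1}^q\nn^{[1]}_\delta(f,a_j)+hL(f,\partial\Delta).
\end{equation}
When preimages of the points are counted, $h$ is by now well understood. Dufresnoy \cite{Du} estimated it. G.~Y.~Zhang found its best value, first for functions omitting $0,1,\infty$ \cite{Zh1} and later for arbitrary points \cite{Zh2}.

Nevanlinna's second main theorem, the integrated counterpart of (\ref{ahl}), was carried over to curves in $\PP^n$ by Cartan \cite{Ca}, Ahlfors \cite{Ah2} and Nochka \cite{No}. Those results concern averages over concentric disks, and their error terms depend on the curve. To our knowledge, (\ref{ahl}) itself has not been extended to any dimension $n\ge2$, where $f$ is no longer a covering of its target. Our first theorem gives the extension.

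\begin{theorem}\label{main}
Let $H_1,\dots,H_q$, $q>2n$, be hyperplanes in general position in $\PP^n$. For every $\eps>0$ there exist $\delta>0$ and $h>0$ such that, for every surface $\Sigma$ and every holomorphic mapping $f:\Sigma\to\PP^n$,
\begin{equation}\label{mainineq}
(q-2n-\eps)A(f,\Sigma)\le\sum_{j=1}^q\nn^{[n]}_\delta(f,H_j)+h\bigl(L(f,\partial\Sigma)+\rho^+(\Sigma)\bigr).
\end{equation}
For no choice of the hyperplanes can $q-2n$ be replaced by a larger number, even when $\Sigma=\overline\Delta$.
\end{theorem}

No nondegeneracy of $f$ is assumed. The five islands theorem, in its quantitative form, takes the following shape.

\begin{corollary}\label{five}
Suppose that $q>2n(n+1)$. For every $\eps>0$ there exist $\delta,h>0$ such that every holomorphic $f:\Sigma\to\PP^n$ has at least
\[
\Bigl(\frac{q-2n(n+1)}{n}-\eps\Bigr)A(f,\Sigma)-h\bigl(L(f,\partial\Sigma)+\rho^+(\Sigma)\bigr)
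\]
$\delta$-islands over $H_1,\dots,H_q$ with multiplicity between $1$ and $n$.
\end{corollary}

Theorem \ref{main} is one case of a principle which says that the theories of Nevanlinna and Ahlfors have the same constants in every dimension. To state it, fix hypersurfaces $D_1,\dots,D_q\subset\PP^n$ of degrees $d_j$, in any position, weights $w_j>0$, levels $M_j\in\{1,2,\dots,\infty\}$, and a bounded upper semicontinuous function $\kappa:\PP^n\to\mathbb R$. The main example is $\kappa=c\mathbf 1_X$, where $c>0$ and $X$ is a subvariety. Put
\[
A_\kappa(f)=\int_\Sigma\kappa(f)\,f^*\omega,\qquad
\NN_{\delta,M}(f)=\sum_{j=1}^q w_j\,\nn_\delta^{[\min\{M_j,M\}]}(f,D_j).
\]
An \emph{entire curve} is a nonconstant holomorphic mapping $g:\C\to\PP^n$. We write
\[
T_\kappa(r,g)=\int_1^r\frac{dt}{t}\int_{\Delta(0,t)}\kappa(g)\,g^*\omega,
\]
and $T(r,g)$ when $\kappa\equiv1$. We denote by $N^{[M]}(r,g,D_j)$ the usual integrated counting function truncated at level $M$, and \emph{we set it equal to zero if $g(\C)\subset D_j$}.

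\begin{theorem}\label{equiv}
The following statements are equivalent.

(i) Every transcendental entire curve $g$ satisfies
\[
\liminf_{r\to\infty}\frac{T_\kappa(r,g)-\sum_j w_jN^{[M_j]}(r,g,D_j)}{T(r,g)}\le0 .
\]

(ii) For every $\eps>0$ there exist $\delta>0$, an integer $M$ and $h>0$ such that, for every surface $\Sigma$ and every holomorphic mapping $f:\Sigma\to\PP^n$,
\[
A_\kappa(f)\le\NN_{\delta,M}(f)+\eps A(f,\Sigma)+h\bigl(L(f,\partial\Sigma)+\rho^+(\Sigma)\bigr).
\]

(iii) For every $\eps>0$ there exists an integer $M$ such that every entire curve $g$ satisfies
\[
T_\kappa(r,g)\le\sum_jw_jN^{[\min\{M_j,M\}]}(r,g,D_j)+\eps T(r,g)
\]
for all $r$ outside a set of finite logarithmic measure.
\end{theorem}

Statement (i) asks for no uniformity in $g$ and concerns only a sequence of radii. It may be verified by any method. Other known second main theorems therefore give further area--length inequalities.

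\begin{corollary}\label{three}
In each of the following cases, for every $\eps>0$ there exist $\delta,h>0$ and an integer $M$ such that the displayed inequality holds for all surfaces $\Sigma$ and all holomorphic mappings $f$ of the indicated kind. We abbreviate $A=A(f,\Sigma)$ and $\Lambda=L(f,\partial\Sigma)+\rho^+(\Sigma)$.

(a) Let $X\subset\PP^n$ be a projective variety, each point of which lies on at most $l$ of the hypersurfaces $D_1,\dots,D_q$, where $q>2l$. For $f:\Sigma\to X$,
\[
(q-2l-\eps)A\le\sum_j d_j^{-1}\,\nn^{[M]}_\delta(f,D_j)+h\Lambda .
\]

(b) Let $H_1,\dots,H_q$, $q>n+1$, be hyperplanes in general position. They determine a finite union $Y$ of proper linear subspaces with the following property. If $U$ is a fixed open neighborhood of $Y$, then for $f:\Sigma\to\PP^n$,
\[
(q-n-1)\int_{f^{-1}(\PP^n\setminus U)}f^*\omega\le\sum_j\nn^{[M]}_\delta(f,H_j)+\eps A+h\Lambda .
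\]

(c) Let $X\subset\PP^n$ be a simple abelian variety and let $D$ be a hypersurface of degree $d$ which cuts a reduced divisor on $X$. For $f:\Sigma\to X$,
\[
(d-\eps)A\le\nn^{[1]}_\delta(f,D)+h\Lambda .
\]
\end{corollary}

Since the topology of $\Sigma$ is arbitrary, a statement about entire curves also controls algebraic curves of every genus.

\begin{corollary}\label{height}
Assume (i). For every $\eps>0$ there exist an integer $M$ and $h>0$ with the following property. If $\Sigma$ is a closed surface of genus $\gamma$, $S\subset\Sigma$ is finite, and $f:\Sigma\to\PP^n$ is holomorphic with image in no $D_j$, then
\begin{align*}
A_\kappa(f)\le{}&\sum_jw_j\sum_{z\notin S}\min\{\operatorname{ord}_zf^*D_j,M_j,M\}\\
&+\eps\deg f+h\max\{0,2\gamma-2+\#S\}.
\end{align*}
\end{corollary}

\begin{remark}
The closest earlier result is Duval's refinement of Brody's lemma \cite{Dv}: if an Ahlfors current charges a compact set, then some entire curve meets that set in positive area. For projective targets this is essentially the implication (i)$\Rightarrow$(ii) for disks, with no divisors and with $\kappa$ the indicator function of the compact set. It contains the linear isoperimetric inequality in compact hyperbolic manifolds, but it does not count intersections. For $n=1$, Bergweiler \cite{Be} derived the qualitative five islands theorem from Nevanlinna's theorem by shrinking the disks and rescaling; we shrink the neighborhoods of the $D_j$ in the same way. Corollary \ref{height} is a counterpart, with counting functions, of Demailly's theorem that hyperbolic varieties are algebraically hyperbolic \cite{De}. In case (a) of Corollary \ref{three}, statement (iii) is a truncated form of the theorem of Eremenko and Sodin \cite{ES}; the question of truncating that theorem is raised in \cite{HVX}.
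\end{remark}

\begin{remark}
For $n=1$ Ahlfors' theorem says more than Theorem \ref{main}, since it allows $\eps=0$ and neighborhoods which are not small. We do not know whether $\eps=0$ is possible in (\ref{mainineq}) for $n\ge2$. Our proof is by compactness and gives no values for $\delta$, $M$ and $h$.
\end{remark}

The substance of the paper is the implication (i)$\Rightarrow$(ii). We prove it for all $C^1$ mappings, with an additional error term that measures the failure of holomorphy (Theorem \ref{smooth}). Here is the plan.

\medskip\noindent\textbf{(A). Reduction to the sphere.} Once non-holomorphic mappings are allowed, each boundary curve can be closed by a cap at a cost controlled by its length. Together with an average over hyperbolic disks, this reduces the problem to $\Sigma=\Cb$ (Section \ref{cap}).

\medskip\noindent\textbf{(B). A potential that records the failure of the inequality.} If the inequality fails on the sphere, a certain signed measure $\Theta$, area minus islands, has positive total mass. This information is lost when one rescales around a point. We replace it by a function $\psi\ge0$ with $\nabla^2\psi\le\Theta$ which vanishes on a definite proportion of the area (Section \ref{sphere}). These two inequalities survive rescaling, and by Jensen's formula they contradict (i) at \emph{all} large radii. The construction of $\psi$ is a classical obstacle problem, used here in the manner of Hopf's maximal ergodic lemma.

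\medskip\noindent\textbf{(C). The choice of a scale.} Inside the zero set of $\psi$ we find a scale at which the mappings converge to a nonconstant curve on a punctured plane (Section \ref{scale}). That a puncture must be allowed appears already in \cite{Dv}. Our selection uses a counting argument of Benjamini and Schramm \cite{BS}.

\medskip\noindent\textbf{(D). Bubbles.} Area may concentrate at points in the limit (Section \ref{limits}). We show that the resulting rational curves have enough islands to account for their own area, without using the islands needed by the limit curve (Section \ref{bubbles}).

\section{Some notations and two preliminary lemmas}\label{notation}

Until Section \ref{proofs}, the data $D_j,w_j,M_j,\kappa$ are fixed and \emph{statement (i) of Theorem \ref{equiv} is assumed}. Put $K=1+\sup|\kappa|$ and $s_j=s_{D_j}$. The letter $C$ denotes constants depending only on these data and on the indicated subscripts. The unit mass at $z$ is $[z]$. We regard $\PP^n$ as isometrically embedded in a Euclidean space, and denote its complex structure by $J$.

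To a mapping $f$ of a Riemann surface into $\PP^n$ we attach the conformally invariant measures
\[
\mu_f=\tfrac12|df|^2dxdy,\qquad
\beta_f=\mu_f-f^*\omega=\tfrac12|f_y-Jf_x|^2dxdy,\qquad
\theta_f=\kappa(f)\mu_f .
\]
Their total masses are denoted by $E(f)$, $B(f)$ and $A_\kappa(f)$. We have $|f^*\omega|\le\mu_f$. If $f$ is holomorphic, then $\beta_f=0$ and $\mu_f=f^*\omega$, so this agrees with the earlier meaning of $A_\kappa$.

Given $\delta$ and $M$, the \emph{weight} of a $\delta$-island $I$ over $D_j$ is $w_j\langle m(I)\rangle_{\min\{M_j,M\}}$. Islands belonging to different indices $j$ are always regarded as different. If the weight of each island is spread over that island with a bounded density, the sum of the resulting measures is called an \emph{island measure} of $f$. Its total mass is $\NN_{\delta,M}(f)$.

For a holomorphic mapping $g$ of a plane domain, let $o_j(g,z)$ be the order of $g^*D_j$ at $z$, with $o_j(g,z)=0$ if the image of $g$ lies in $D_j$. Put
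\[
\nu_g=\sum_z\sum_jw_j\langle o_j(g,z)\rangle_{M_j}[z],\qquad
N(r,g)=\int_1^r\nu_g(\Delta(0,t))\frac{dt}t .
\]
For an entire curve, $N(r,g)$ is the sum that occurs in (i).

The result to be proved is the following.

\begin{theorem}\label{smooth}
For every $\eps>0$ there exist $\delta>0$, an integer $M$ and $h>0$ such that, for every surface $\Sigma$ and every $C^1$ mapping $f:\Sigma\to\PP^n$,
\begin{equation}\label{smoothineq}
A_\kappa(f)\le\NN_{\delta,M}(f)+\eps E(f)+h\bigl(B(f)+L(f,\partial\Sigma)+\rho^+(\Sigma)\bigr).
\end{equation}
\end{theorem}

\begin{remark}
If $f$ is holomorphic for an almost complex structure $J'$ on $\PP^n$, then $B(f)\le\|J'-J\|_\infty^2E(f)$. Hence (\ref{mainineq}) also holds for pseudoholomorphic curves, provided that $\|J'-J\|_\infty$ is small in terms of $\eps$ and the hyperplanes.
\end{remark}

\begin{lemma}\label{rational}
If $g:\C\to\PP^n$ is rational or constant, then $\theta_g(\C)\le\nu_g(\C)$.
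\end{lemma}

\begin{proof}
We may assume that $g$ is not constant. For $\zeta\neq0$, the equation $e^z=\zeta$ has at most $t/\pi+1$ solutions in $\Delta(0,t)$, and their number is asymptotic to $t/\pi$. By dominated convergence, the functions $T$, $T_\kappa$, $N$ of the transcendental curve $g(e^z)$, divided by $r/\pi$, tend to $\mu_g(\C)$, $\theta_g(\C)$, $\nu_g(\C\setminus\{0\})$ respectively. Now apply (i).
\end{proof}

The next lemma is a standard consequence of the isoperimetric inequality. The case $a=0$ is that of a disk.

\begin{lemma}\label{decay}
There is a constant $\alpha>0$ with the following property. Let $f:\C\to\PP^n$ be $C^1$, let $0\le a<b$, and for $R\ge1$ put $V_R=\{a/R<|z-p|<bR\}$. If $\mu_f(V_R)\le1/2$, then
\[
\mu_f(V_1)\le R^{-\alpha}\mu_f(V_R)+\beta_f(V_R).
\]
\end{lemma}

\begin{proof}
Let $1\le t\le R$, and let $\ell_i$ be the lengths of the images of the one or two boundary circles of $V_t$. We claim that
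\begin{equation}\label{iso}
\Bigl|\int_{V_t}f^*\omega\Bigr|\le C_0\sum\ell_i^2 .
\end{equation}
The left side is at most $1/2$, so we may assume that the $\ell_i$ are small. Each boundary curve then bounds a cone of area $O(\ell_i^2)$ in a small ball. Adding the cones gives a cycle, on which $\omega$ has an integer period. Thus $\int_{V_t}f^*\omega$ is within $C_0\sum\ell_i^2$ of an integer. Since $0$ is a nearest integer, (\ref{iso}) follows.

Put $u(s)=\mu_f(V_{e^s})-\beta_f(V_R)$ for $0\le s\le\log R$. The Schwarz inequality gives $\sum\ell_i^2\le4\pi u'(s)$ at $t=e^s$, so (\ref{iso}) yields $u\le4\pi C_0u'$. With $\alpha=1/(4\pi C_0)$, the function $e^{-\alpha s}u(s)$ is nondecreasing. Compare $s=0$ with $s=\log R$.
\end{proof}

\section{Limits of almost holomorphic mappings}\label{limits}

In this section and the next, $f_k:\Cb\to\PP^n$ is a sequence of $C^1$ mappings, given together with positive numbers $\delta_k\to0$ and integers $M^{(k)}\to\infty$. The islands of $f_k$ and their weights are taken with $\delta=\delta_k$ and $M=M^{(k)}$. We write $\mu_k,\beta_k,\theta_k$ for the measures of $f_k$. Convergence of measures on a domain is tested on continuous functions of compact support.

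\begin{definition}
The sequence is \emph{admissible} on a domain $\Omega\subset\C$ if, on every compact subset of $\Omega$, the masses of $\mu_k$ are bounded and the masses of $\beta_k$ tend to zero.
\end{definition}

The following is a version of Gromov's compactness theorem (compare \cite{PW}).

\begin{lemma}\label{compact}
An admissible sequence has a subsequence with the following properties.

(a) $f_k$ converges almost everywhere, and weakly in $W^{1,2}_{\rm loc}(\Omega)$, to a holomorphic mapping $g:\Omega\to\PP^n$.

(b) $\mu_k\to\mu=\mu_g+\sum_{z\in S}a_z[z]$, where $S$ is closed and discrete in $\Omega$ and the $a_z$ are positive integers. Moreover, $f_k\to g$ strongly in $W^{1,2}_{\rm loc}(\Omega\setminus S)$.

(c) $\theta_k\to\theta$, where $|\theta|\le K\mu$ and $\theta\le\theta_g+\sum_{z\in S}\theta(\{z\})[z]$.

(d) Let $z_0\in\Omega$. Given any subsequence, there are arbitrarily small disks $V$ centered at $z_0$ for which the following holds along a further subsequence. Whenever $g(\Omega)\not\subset D_j$, no island of $f_k$ over $D_j$ meets $\partial V$, and the multiplicities of those contained in $V$ add up to
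\[
o_j(g,z_0)+d_j\,\mu(\{z_0\}).
\]
\end{lemma}

\begin{proof}
Choose a subsequence for which $f_k\to g$ weakly and almost everywhere, $\mu_k\to\mu$ and $\theta_k\to\theta$. Then $\mu_g\le\mu$ and $|\theta|\le K\mu$. Since $\beta_k\to0$, we have $g_y=Jg_x$ almost everywhere.

Let $S$ be the closed discrete set of points with $\mu(\{z\})\ge1/2$. For $z_1\notin S$ choose $t_0$ with $\mu(\overline{\Delta(z_1,2t_0)})<1/2$. Lemma \ref{decay} gives, in the limit,
\[
\mu_g(\Delta(z,t))\le(t/t_0)^\alpha\qquad(|z-z_1|<t_0,\ t<t_0).
\]
By Morrey's lemma $g$ is continuous on $\Omega\setminus S$, hence holomorphic there. Its area is locally finite, so the points of $S$ are removable singularities. This proves (a).

Fix $z_0\in\Omega$ and any subsequence. By the theorems of Fubini and Fatou, for almost every small $t$ the disk $V=\Delta(z_0,t)$ satisfies $\mu(\partial V)=0$, $f_k\to g$ almost everywhere on $\partial V$, and $\liminf\int_{\partial V}|df_k|^2|dz|<\infty$. Along a further subsequence, the curves $f_k|_{\partial V}$ therefore have bounded length and converge uniformly to $g|_{\partial V}$. Joining corresponding points by short geodesics gives an annulus whose area tends to zero. This annulus, $f_k|_V$ and $-g|_V$ form a cycle $\Gamma_k$, and
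\[
\deg\Gamma_k=\int_{\Gamma_k}\omega\longrightarrow\mu(V)-\mu_g(V).
\]
Hence $(\mu-\mu_g)(\Delta(z_0,t))$ is an integer for almost every small $t$. Being monotone in $t$, it is constant for small $t$. This gives the form of $\mu$ in (b). Off $S$ the energies converge, so the weak convergence is strong.

In particular the densities of $\mu_k$ converge in $L^1_{\rm loc}(\Omega\setminus S)$. Since $\kappa$ is bounded and $\limsup\kappa(f_k)\le\kappa(g)$ almost everywhere, Fatou's lemma gives $\theta\le\theta_g$ off $S$. This is (c).

For (d), take $V$ as above and so small that $\overline V\setminus\{z_0\}$ meets neither $S$ nor any $g^{-1}(D_j)$ with $g(\Omega)\not\subset D_j$. For such $j$ and large $k$, the function $s_j$ has a positive lower bound on the annulus, independent of $k$. So no island meets $\partial V$, and
\[
\sum_{I\subset V}m(I)-o_j(g,z_0)=\Gamma_k\cdot D_j=d_j\deg\Gamma_k=d_j\,\mu(\{z_0\}).\qedhere
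\]
\end{proof}

An admissible sequence with the properties (a)--(d) will be called \emph{convergent}. Its subsequences are convergent too, with the same limits $g,\mu,\theta$.

\section{Counting the islands of a bubble}\label{bubbles}

For a family $\mathcal I$ of islands, let $W(\mathcal I)$ be its total weight, and let $m_j(\mathcal I)$ be the total multiplicity of its members over $D_j$. The upper bounds for $m_j$ in the next lemma are what prevent an island from being counted twice.

\begin{lemma}\label{bubble}
Let $f_k$ be convergent on $\Omega$, let $z_0\in\Omega$, put $a=\mu(\{z_0\})$, and let $U$ be a neighborhood of $z_0$.

(I) Along a subsequence there are families $\mathcal I_k$ of islands of $f_k$, contained in $U$, with
\[
m_j(\mathcal I_k)\le d_ja\ \text{ for all }j,\qquad\liminf W(\mathcal I_k)\ge\theta(\{z_0\}).
\]

(II) Along a subsequence there are families $\mathcal J_k$ of islands of $f_k$, contained in $U$, with
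\[
m_j(\mathcal J_k)\le d_ja+o_j(g,z_0)\ \text{ for all }j,\qquad
\liminf W(\mathcal J_k)\ge\theta(\{z_0\})+\nu_g(\{z_0\}).
\]
\end{lemma}

\begin{proof}
We use induction on the integer $a$, for all convergent sequences at once. If $a=0$, then $\theta(\{z_0\})=0$, and the empty families satisfy (I).

\medskip\noindent\textbf{Step 1: (I) implies (II) for the same $a$.}
Choose a disk $V\subset U$ and a subsequence as in Lemma \ref{compact}(d). Apply (I) to this subsequence with $V$ in place of $U$. For each $j$ with $g(\Omega)\not\subset D_j$, add to $\mathcal I_k$ all the other islands over $D_j$ which lie in $V$, and call the result $\mathcal J_k$. For these $j$ we have $m_j(\mathcal J_k)=d_ja+o_j(g,z_0)$. The added islands thus have total multiplicity at least $o_j(g,z_0)$. By subadditivity, their total weight is at least $w_j\langle o_j(g,z_0)\rangle_{M_j}$ once $M^{(k)}\ge o_j(g,z_0)$. For the remaining $j$ nothing is added, and $o_j(g,z_0)=0$. This proves (II).

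\medskip\noindent\textbf{Step 2: for $a\ge1$, (I) follows from (II) for smaller values.}
Take a closed disk $F\subset\Omega$ centered at $z_0$ with $\mu(F\setminus\{z_0\})<1/2$. For large $k$, let $\Delta(z_k,t_k)$ be a disk of least radius such that
\begin{equation}\label{least}
\mu_k(\Delta(z_k,t_k)\cap F)\ge a-\tfrac12 .
\end{equation}
For any fixed small $t$ and large $k$, the disk $\Delta(z_0,t)$ satisfies (\ref{least}), whereas $\mu_k(F\setminus\Delta(z_0,t))<1/2$. Hence $t_k\to0$ and $z_k\to z_0$.

The mappings $f_k'(z)=f_k(z_k+t_kz)$ are admissible on $\C$. Pass to a convergent subsequence, with limits $g',\mu',\theta'$. We have $a-\frac12\le\mu'(\C)\le a$. So $g'$ has finite area and is rational or constant. Therefore $\mu'(\C)$ is an integer, and
\begin{equation}\label{noloss}
a=\mu'(\C)=\deg g'+\sum_y\mu'(\{y\}).
\end{equation}
By (\ref{noloss}), $\limsup_k\mu_k(\Delta(z_0,t)\setminus\Delta(z_k,Rt_k))$ tends to zero as $t\to0$ and $R\to\infty$. As $|\theta_k|\le K\mu_k$, it follows that
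\begin{equation}\label{thetaloss}
\theta'(\C)=\theta(\{z_0\}).
\end{equation}
Every atom of $\mu'$ is smaller than $a$. Indeed, if $\mu'(\{y\})=a$, the smaller disk $\Delta(z_k+t_ky,t_k/2)$ would satisfy (\ref{least}) for large $k$.

Let $Y$ be the finite set of all atoms of $\mu'$ and of $\nu_{g'}$. Choose disjoint bounded neighborhoods of its points, and apply (II) to $f'_k$ at these points in succession. Let $\mathcal I_k$ be the union of the resulting families, carried back to the original variable. For large $k$ its members lie in $U$. By (\ref{noloss}),
\[
m_j(\mathcal I_k)\le\sum_{y\in Y}\bigl(d_j\mu'(\{y\})+o_j(g',y)\bigr)\le d_j\sum_{y\in Y}\mu'(\{y\})+d_j\deg g'=d_ja .
\]
By Lemma \ref{rational} and Lemma \ref{compact}(c),
\[
\liminf W(\mathcal I_k)\ge\sum_{y\in Y}\theta'(\{y\})+\nu_{g'}(\C)\ge\sum_{y\in Y}\theta'(\{y\})+\theta_{g'}(\C)\ge\theta'(\C).
\]
With (\ref{thetaloss}) this gives (I).
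\end{proof}

\begin{corollary}\label{semicont}
Let $f_k$ be convergent on $\Omega$, and let $\nu_k$ be island measures of $f_k$ which converge on $\Omega$ to a measure $\nu$. Then
\[
\theta-\nu\le\theta_g-\nu_g .
\]
\end{corollary}

\begin{proof}
Let $z\in\Omega$. For every compact neighborhood $U\subset\Omega$ of $z$, (II) gives
\[
\nu(U)\ge\limsup\nu_k(U)\ge\theta(\{z\})+\nu_g(\{z\}).
\]
Shrinking $U$, we obtain $\nu\ge\nu_g+\sum_{z\in S}\theta(\{z\})[z]$. Now use Lemma \ref{compact}(c).
\end{proof}

\section{The choice of a scale}\label{scale}

The aim of this section is the following theorem.

\begin{theorem}\label{select}
Let $f_k:\Cb\to\PP^n$ be $C^1$ mappings with $E(f_k)\ge1$ and $B(f_k)/E(f_k)\to0$. Let $Z_k\subset\C$ be measurable sets with $\mu_k(Z_k)\ge\eta E(f_k)$, where $\eta>0$ is fixed. After passing to a subsequence and making a complex affine change of variable for each $k$, the following hold.

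(a) The sequence is convergent on $\C\setminus\{p\}$ for some $p$ with $|p|\ge3/4$, and its limit $g$ is not constant.

(b) The Lebesgue measure of $Z_k\cap\Delta(0,1/2)$ is bounded below by a positive constant.
\end{theorem}

We first consider a single mapping $f:\Cb\to\PP^n$ with $E=E(f)\ge1$, and write $\mu=\mu_f$, $\beta=\beta_f$. For $x\in\C$, let $r(x)$ be the least radius with
\[
\mu(\Delta(x,r(x)))=\tfrac14 .
\]
Then $|r(x)-r(y)|\le|x-y|$. Choose a maximal disjoint family of disks $\Delta(x_i,r_i/10)$, where $r_i=r(x_i)$. For each $x$ there is an $i$ with
\[
|x-x_i|<\tfrac1{10}(r(x)+r_i)\le\tfrac1{10}(2r_i+|x-x_i|),
\]
so the disks $W_i=\Delta(x_i,r_i/2)$ cover $\C$. Comparing Euclidean areas, we have
\begin{equation}\label{pack}
\#\{i:\ r_i\ge t,\ |x_i-z|\le\lambda t\}\le(10\lambda+1)^2
\end{equation}
for all $z\in\C$ and $t,\lambda>0$. On $\Delta(x_i,3r_i/4)$ we have $r_i/4\le r\le2r_i$. By (\ref{pack}), these disks overlap at most $61^2$ times.

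\begin{definition}
Let $\sigma$ be a finite positive measure on $\C$, and let $R\ge2$, $s>0$. The index $i$ is \emph{$(\sigma,R,s)$-crowded} if
\[
\sigma\bigl(\Delta(x_i,Rr_i)\setminus\Delta(p,r_i/R)\bigr)>s\quad\text{for every }p\in\C .
\]
\end{definition}

The next lemma and its proof are adapted from \cite[Lemma 2.3]{BS}, which concerns finite sets of points.

\begin{lemma}\label{crowd}
At most $C_R\,\sigma(\C)/s$ indices are $(\sigma,R,s)$-crowded.
\end{lemma}

\begin{proof}
For each $v\in\{0,\frac13\}^2$, the squares
\[
2^{-m}\bigl([0,1)^2+u+(-1)^mv\bigr),\qquad u\in\mathbb Z^2,
\]
form nested partitions of the plane, indexed by the generation $m\in\mathbb Z$. An interval shorter than $2^{-m}/3$ contains at most one point of $2^{-m}\mathbb Z/3$. Hence each disk $\Delta(x_i,Rr_i)$ lies in a square $Q_i$, of one of the four systems, with side at most $12Rr_i$. By (\ref{pack}), a given square equals $Q_i$ for at most $C_R$ indices.

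Fix an integer $l$ with $2^l\ge12R^2$. Call a square $Q$ of generation $m$ \emph{spread} if $\sigma(Q\setminus Q')>s$ for each of its subsquares $Q'$ of generation $m+l$. Such a subsquare of $Q_i$ lies in a disk of radius $r_i/R$. So $Q_i$ is spread whenever $i$ is crowded, and it suffices to count the spread squares of one system.

Put $\varphi(Q)=\min\{\sigma(Q),s/2\}$, and let $\Phi_m$ be the sum of $\varphi$ over generation $m$. Subdividing a square does not decrease its contribution, and $0\le\Phi_m\le\sigma(\C)$. If $Q$ is spread, then either two of the $Q'$ have mass at least $s/2$, or those of mass less than $s/2$ have total mass greater than $s$. In both cases
\[
\sum_{Q'}\varphi(Q')\ge s\ge\varphi(Q)+s/2.
\]
Thus generation $m$ contains at most $2(\Phi_{m+l}-\Phi_m)/s$ spread squares. Summing over $m$ gives at most $2l\sigma(\C)/s$.
\end{proof}

\begin{lemma}\label{many}
For each $\eta>0$ there is $c>0$, independent of $f$, with the following property. If $\beta(\C)\le cE$ and $\mu(Z)\ge\eta E$, then at least $\eta E$ indices satisfy $\mu(Z\cap W_i)\ge c$.
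\end{lemma}

\begin{proof}
Let $R\ge100$, to be chosen later. We divide the indices into three classes.

\medskip\noindent\textbf{Class 1.} The $(\mu,R,\frac18)$-crowded indices. There are at most $C_RE$ of them.

For any other index, choose a disk $S_i$ of radius $r_i/R$ with
\begin{equation}\label{sparse}
\mu(\Delta(x_i,Rr_i)\setminus S_i)\le\tfrac18 .
\end{equation}
Then $\mu(S_i\cap\Delta(x_i,r_i))\ge\frac18$, and in particular $S_i\subset\Delta(x_i,1.1\,r_i)$.

\medskip\noindent\textbf{Class 2.} The indices for which $r>r_i/R$ throughout $S_i$. If $z\in S_i$, then $r_i\ge r(z)/3$ and $|x_i-z|\le2Rr(z)$. By (\ref{pack}), these disks $S_i$ overlap at most $C_R$ times. Each has mass at least $\frac18$, so this class also has at most $C_RE$ members.

\medskip\noindent\textbf{Class 3.} The indices for which some $y_i\in S_i$ has $r(y_i)\le r_i/R$. We show that the corresponding $W_i$ carry little mass. Since $r$ is $1$-Lipschitz, $0.9\,r_i\le|x_i-y_i|\le1.1\,r_i$. Hence
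\[
W_i\subset\{r_i/4<|z-y_i|<2r_i\}\subset V_i:=\{4r_i/R<|z-y_i|<Rr_i/8\}.
\]
Since $S_i\subset\Delta(y_i,2r_i/R)$, (\ref{sparse}) gives $\mu(V_i)\le\frac18$. By Lemma \ref{decay},
\begin{equation}\label{neck}
\mu(W_i)\le(R/16)^{-\alpha}\mu(V_i)+\beta(V_i).
\end{equation}

We claim that the annuli $V_i$ overlap at most $C\log R$ times. Let $z\in V_i$ and $d=|z-y_i|$. The disk $\Delta(z,d/2)$ lies in $\Delta(x_i,Rr_i)\setminus S_i$, so
\[
2r_i/R\le d/2\le r(z)\le d+r_i/R\le Rr_i/4 .
\]
For a given $z$, the possible values of $r_i$ thus lie in at most $C\log R$ intervals of the form $[t,2t]$. Suppose that $z\in V_i\cap V_{i'}$ and that $r_i,r_{i'}$ lie in the same interval. Then $|x_i-x_{i'}|\le3(R/8+1.1)r_i$, and so $\Delta(x_{i'},r_{i'})\subset\Delta(x_i,Rr_i)$. The first of these disks has mass $\frac14$, so by (\ref{sparse}) it meets $S_i$. This gives $|x_i-x_{i'}|\le4r_i$. By (\ref{pack}), there are at most $81^2$ such $i'$, and the claim follows.

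Summing (\ref{neck}), we get
\[
\sum_{\text{Class 3}}\mu(W_i)\le C\log R\,\bigl((R/16)^{-\alpha}+c\bigr)E\le\tfrac12\eta E,
\]
if first $R$ is chosen large and then $c$ small. The numbers $\mu(Z\cap W_i)$ of the first two classes therefore add up to at least $\eta E/2$. There are at most $C_RE$ of them. After decreasing $c$, those smaller than $c$ contribute at most $\eta E/4$. Each of the others is at most $\frac14$, so there are at least $\eta E$ of the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{select}]
Write $E_k=E(f_k)$. Choose $\lambda_k\to\infty$ with $\lambda_kB(f_k)\le E_k$, and put $\sigma_k=\mu_k+\lambda_k\beta_k$. Then $\sigma_k(\C)\le2E_k$. Construct the disks above for $f_k$.

By Lemma \ref{crowd} there are constants $b_1,b_2,\dots$, independent of $k$, such that at most $2^{-l-2}\eta E_k$ indices are $(\sigma_k,2^l,b_l)$-crowded. By bounded overlap there is a constant $b_0$ such that at most $\eta E_k/4$ indices have $\sigma_k(\Delta(x_i,3r_i/4))>b_0$. Altogether this excludes at most $\eta E_k/2$ indices. For large $k$, Lemma \ref{many} gives an index $i$ which is not excluded and has $\mu_k(Z_k\cap W_i)\ge c$.

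Change the variable so that $x_i=0$ and $r_i=1$. Then
\begin{equation}\label{norm}
\mu_k(\Delta)=\tfrac14,\qquad\mu_k(Z_k\cap\Delta(0,\tfrac12))\ge c,\qquad\sigma_k(\Delta(0,\tfrac34))\le b_0,
\end{equation}
and for each $l\ge1$ there is a point $p_{l,k}$, which may be taken in $\Delta(0,2^l+1)$, with
\[
\sigma_k\bigl(\Delta(0,2^l)\setminus\Delta(p_{l,k},2^{-l})\bigr)\le b_l .
\]
Pass to a subsequence such that $p_{l,k}\to p_l$ for every $l$. Suppose that the masses of $\sigma_k$ are unbounded in every neighborhood of a point $z$. Then $|z-p_l|\le2^{-l}$ whenever $2^l>|z|$, and $|z|\ge3/4$ by (\ref{norm}). So there is at most one such point. Call it $p$, and put $p=1$ if there is none.

The measures $\sigma_k$ are locally bounded on $\C\setminus\{p\}$. Hence the sequence is admissible there, and we may assume that it is convergent. By (\ref{norm}), the limit of $\mu_k$ has no atom in $\Delta(0,\frac34)$. The densities of $\mu_k$ therefore converge to that of $\mu_g$ in $L^1(\Delta(0,\frac12))$, and in particular they are uniformly integrable on this disk. The middle relation of (\ref{norm}) now gives both (b) and $\mu_g\neq0$.
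\end{proof}

\section{The inequality for mappings of the sphere}\label{sphere}

For a signed measure $\Theta$, the inequality $\nabla^2\psi\le\Theta$ is understood in the sense of distributions. It is invariant under conformal changes of variable.

\begin{lemma}\label{hopf}
Let $\Theta$ be a signed measure on $\Cb$ with bounded density with respect to spherical area, and suppose that $\Theta(\Cb)>0$. Then there is $\psi\in W^{1,2}(\Cb)$ such that
\[
\psi\ge0,\qquad\nabla^2\psi\le\Theta,\qquad\Theta(\{\psi=0\})\ge\Theta(\Cb).
\]
\end{lemma}

\begin{proof}
On the cone of nonnegative functions in $W^{1,2}(\Cb)$ consider
\[
\mathcal E(\psi)=\frac12\int|\nabla\psi|^2+\int\psi\,d\Theta .
\]
If $\bar\psi\ge0$ is the mean of $\psi$, the Poincar\'e inequality shows that $\int\psi\,d\Theta=\bar\psi\,\Theta(\Cb)+O(\|\nabla\psi\|_2)$. So $\mathcal E$ is coercive on the cone and has a minimizer $\psi$. Adding small multiples of nonnegative test functions gives $\nabla^2\psi\le\Theta$.

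For $t>0$, the function $\max\{\psi-t,0\}$ belongs to the cone, and its Dirichlet integral is at most that of $\psi$. Minimality gives $\int\min\{\psi,t\}\,d\Theta\le0$. Dividing by $t$ and letting $t\to0$, we obtain $\Theta(\{\psi>0\})\le0$.
\end{proof}

\begin{theorem}\label{spherethm}
For every $\eps>0$ there exist $\delta>0$, an integer $M$ and $h>0$ such that every $C^1$ mapping $f:\Cb\to\PP^n$ satisfies
\[
A_\kappa(f)\le\NN_{\delta,M}(f)+\eps E(f)+h(B(f)+1).
\]
\end{theorem}

\begin{proof}
Otherwise there are $\eps>0$ and mappings $f_k$ with
\begin{equation}\label{contra}
A_\kappa(f_k)>\NN_{1/k,k}(f_k)+2\eps E(f_k)+k(B(f_k)+1).
\end{equation}
Since $A_\kappa\le KE$, we have $E(f_k)\to\infty$ and $B(f_k)/E(f_k)\to0$. Take $\delta_k=1/k$ and $M^{(k)}=k$, let $\nu_k$ be an island measure of $f_k$, and put
\[
\Theta_k=\theta_k-\nu_k-\eps\mu_k .
\]
Then $\Theta_k\le K\mu_k$, and $\Theta_k(\Cb)>\eps E(f_k)$ by (\ref{contra}). Let $\psi_k$ be given by Lemma \ref{hopf}, and let $Z_k$ be its zero set in $\C$. We have
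\[
\mu_k(Z_k)\ge(\eps/K)E(f_k).
\]
Apply Theorem \ref{select}, making the same changes of variable in $\psi_k$ and $\nu_k$. We obtain a convergent sequence on $\Omega=\C\setminus\{p\}$ with a nonconstant limit $g$.

We show that a subsequence of $\psi_k$ converges in $L^1_{\rm loc}(\Omega)$. Let $G$ be a domain of diameter $d$ which is relatively compact in $\Omega$ and contains $\overline{\Delta(0,1/2)}$. The potentials
\[
P_k(z)=\frac K{2\pi}\int_G\log\frac d{|z-\zeta|}\,d\mu_k(\zeta)
\]
are bounded in $L^1(G)$. Both $P_k$ and $\psi_k+P_k$ are nonnegative and superharmonic on $G$, the latter after modification on a null set. They agree almost everywhere on $Z_k\cap\Delta(0,\frac12)$. The measure of this set is bounded below, so their means over it are bounded.

A sequence of nonnegative superharmonic functions on a domain either tends to $+\infty$ locally uniformly or has a subsequence that converges in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. We have just excluded the first alternative for all subsequences of $P_k$ and of $\psi_k+P_k$. Exhausting $\Omega$ by such domains $G$, we may assume that $\psi_k\to\psi\ge0$ in $L^1_{\rm loc}(\Omega)$.

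Since $0\le\nu_k\le K\mu_k-\nabla^2\psi_k$, the measures $\nu_k$ are locally bounded on $\Omega$, and we may assume that $\nu_k\to\nu$. By Corollary \ref{semicont} and $\mu\ge\mu_g$,
\begin{equation}\label{limitineq}
\nabla^2\psi\le\theta-\nu-\eps\mu\le\theta_g-\nu_g-\eps\mu_g\quad\text{on }\Omega .
\end{equation}

Put $\tilde g(z)=g(p+e^z)$ and $\tilde\psi(z)=\psi(p+e^z)$. Then $\tilde g$ is a transcendental entire curve, and (\ref{limitineq}) holds for $\tilde\psi$ and $\tilde g$ on all of $\C$. In particular $\tilde\psi$ is a difference of subharmonic functions. Let $\Psi(r)\ge0$ be its mean over $|z|=r$. Jensen's formula gives
\[
-2\pi\Psi(1)\le2\pi\bigl(\Psi(r)-\Psi(1)\bigr)\le T_\kappa(r,\tilde g)-N(r,\tilde g)-\eps T(r,\tilde g)
\]
for every $r\ge1$. As $T(r,\tilde g)\to\infty$, the lower limit in (i) is at least $\eps$ for $\tilde g$. This is a contradiction.
\end{proof}

\section{From the sphere to arbitrary surfaces}\label{cap}

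\begin{lemma}\label{caplemma}
Let $0<\delta\le1$ and let $M$ be a positive integer. Let $\Sigma$ have $b\ge1$ boundary curves, let $f:\Sigma\to\PP^n$ be $C^1$, and put $L=L(f,\partial\Sigma)$. Then $\Sigma$ is contained in a closed surface $\widehat\Sigma$ of the same genus, and $f$ has a $C^1$ extension $\hat f:\widehat\Sigma\to\PP^n$, such that
\[
\mu_{\hat f}(\widehat\Sigma\setminus\Sigma)\le C(L+b),\qquad
\NN_{\delta,M}(\hat f)\le\NN_{\delta/2,M}(f)+C_{\delta,M}(L+b).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be a boundary curve and put $\ell=L(f,\Gamma)+1$. Choose on $\Gamma$ a positive real analytic length element of total length $\ell$ which dominates the one induced by $f$. It identifies $\Gamma$ analytically with $\mathbb R/\ell\mathbb Z$, in such a way that $f|_\Gamma$ is $1$-Lipschitz. Along this identification weld to $\Sigma$ the flat cylinder $(\mathbb R/\ell\mathbb Z)\times[0,\infty)$, completed by a point at infinity. Doing this for every $\Gamma$ gives $\widehat\Sigma$.

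Map the part of the cap of height at least $1$ to a fixed point of $\PP^n$. Divide the rest into $\lfloor\ell\rfloor$ equal rectangles, of height $1$ and width between $1$ and $2$, and map their vertical sides to shortest geodesics. The boundary of each rectangle is now mapped with a uniformly bounded Lipschitz constant. Up to a uniformly small perturbation there are only finitely many such loops, and $\PP^n$ is simply connected. So the mapping extends over the rectangles with a uniformly bounded Lipschitz constant.

The extension $f_0$ has energy at most $C\ell$ on the cap. Moreover, the closed cap is covered by at most $C\ell/\delta^2$ connected sets, which we call cells, on each of which every $s_j\circ f_0$ oscillates by less than $\delta/4$.

To smooth $f_0$, take any $C^1$ extension $f_1$ of $f$ with values in the ambient Euclidean space. The Lipschitz function $f_0-f_1$ vanishes on $\Sigma$. Approximate it, uniformly and in $W^{1,2}$, by smooth functions supported in the open caps, add $f_1$, and project onto $\PP^n$. This gives a $C^1$ extension $\hat f$ which satisfies the energy bound and has oscillations less than $\delta/2$ on the cells.

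Let $I$ be a $\delta$-island of $\hat f$ over $D_j$. Suppose first that $I$ contains a point of a closed cap at which $s_j\circ\hat f\le\delta/2$. Then $I$ contains a cell. So there are at most $C(L+b)/\delta^2$ such islands, each of weight at most $w_jM$. Otherwise, the components of $I\cap\{s_j\circ\hat f<\delta/2\}$ have closures disjoint from the closed caps. They are $(\delta/2)$-islands of $f$, and their multiplicities add up to $m(I)$. By subadditivity their total weight is at least the weight of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Call a class of surfaces \emph{good} if for every $\eps>0$ there are $\delta,M,h$ such that
\begin{equation}\label{weak}
A_\kappa(f)\le\NN_{\delta,M}(f)+\eps E(f)+h\bigl(B(f)+L(f,\partial\Sigma)+\rho^+(\Sigma)+1\bigr)
\end{equation}
for all $C^1$ mappings of all surfaces in the class. By subadditivity, $\NN_{\delta,M}(f)$ does not decrease when $\delta$ decreases, so we may always take $\delta\le1$. The sphere is good by Theorem \ref{spherethm}.

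\medskip\noindent\textbf{Step 1: the disk.}
In Lemma \ref{caplemma}, the values of $A_\kappa$, $E$ and $B$ for $f$ and for $\hat f$ differ by at most $C(L+b)$. Also $b\le\rho^+(\Sigma)+2$ and $\rho^+(\widehat\Sigma)\le\rho^+(\Sigma)$. Thus (\ref{weak}) for $\hat f$ implies (\ref{weak}) for $f$, with $\delta/2$ and a larger $h$. In particular the disk is good.

\medskip\noindent\textbf{Step 2: closed surfaces.}
Let $\delta,M,h$ be the constants for the disk corresponding to $\eps$. Let $\Sigma$ be closed, and let $\nu$ be an island measure of $f:\Sigma\to\PP^n$. Remove three points from $\Sigma$. The remaining surface $\Sigma^*$ has a complete hyperbolic metric of area $2\pi(3-\chi(\Sigma))\le2\pi(\rho^+(\Sigma)+3)$. Let $\varpi:\mathbb H\to\Sigma^*$ be the universal covering, $\mathcal F$ a fundamental domain, and $F=f\circ\varpi$. Let $V_{y,t}\subset\mathbb H$ be the closed hyperbolic disk with center $y$ and radius $t$, and let $v(t)$ be its area. If $\sigma$ is a finite signed measure on $\Sigma^*$ and $\tilde\sigma$ is its lift, unfolding gives
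\begin{equation}\label{unfold}
\int_{\mathcal F}\tilde\sigma(V_{y,t})\,dy=v(t)\,\sigma(\Sigma^*),
\end{equation}
where $dy$ is hyperbolic area.

An island $\tilde I$ of $F|_{V_{y,t}}$ is a relatively compact component of $\{s_j\circ F<\delta\}$. Its stabilizer in the covering group is finite, hence trivial. So $\varpi$ maps $\tilde I$ homeomorphically onto $I\cap\Sigma^*$, for an island $I$ of $f$. This image is relatively compact in $\Sigma^*$, so $I$ contains none of the three points, and $m(\tilde I)=m(I)$. It follows that $\NN_{\delta,M}(F|_{V_{y,t}})\le\tilde\nu(V_{y,t})$. Therefore, for $V=V_{y,t}$,
\begin{equation}\label{local}
\theta_F(V)\le\tilde\nu(V)+\eps\mu_F(V)+h\bigl(\beta_F(V)+L(F,\partial V)+1\bigr).
\end{equation}
For any $\lambda>0$ we have, in the hyperbolic metric,
\[
\int_1^2L(F,\partial V_{y,t})\,dt\le\int_{V_{y,2}}|dF|\le\lambda\,\mu_F(V_{y,2})+\frac{v(2)}{2\lambda}.
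\]
Put $\bar v=\int_1^2v(t)\,dt$ and $\lambda=\eps\bar v/(hv(2))$. Integrate (\ref{local}) over $t\in[1,2]$ and $y\in\mathcal F$, use (\ref{unfold}), and divide by $\bar v$. The result is
\[
A_\kappa(f)\le\NN_{\delta,M}(f)+2\eps E(f)+hB(f)+C_\eps(\rho^+(\Sigma)+3).
\]
So the class of closed surfaces is good. By the argument of Step 1, the class of all surfaces is good.

\medskip\noindent\textbf{Step 3: removal of the constant term.}
For each positive integer $d$ there is a holomorphic covering $\varpi:\Sigma'\to\Sigma$ of degree $d$, possibly branched, with $\rho^+(\Sigma')=d\rho^+(\Sigma)$. For the disk and the sphere take $z\mapsto z^d$. For any other surface take a connected unbranched cyclic covering.

Replacing $f$ by $f\circ\varpi$ multiplies $A_\kappa$, $E$, $B$ and $L$ by $d$. The islands of $f\circ\varpi$ are the components of the preimages of the islands $I$ of $f$. A component of degree $e$ over $I$ has multiplicity $e\,m(I)$, so its weight is at most $e$ times that of $I$. Hence $\NN_{\delta,M}(f\circ\varpi)\le d\,\NN_{\delta,M}(f)$. Apply (\ref{weak}) to $f\circ\varpi$, divide by $d$, and let $d\to\infty$. This gives (\ref{smoothineq}).
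\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{equiv}]
The implication (i)$\Rightarrow$(ii) is Theorem \ref{smooth} for holomorphic mappings, and (iii)$\Rightarrow$(i) is immediate.

The implication (ii)$\Rightarrow$(iii) is the usual integration of an area--length inequality (compare \cite{Mi}). Let $A(t)$ and $L(t)$ be the area and the boundary length of an entire curve $g$ on $|z|\le t$. Apply (ii) on this disk, noting that there are no islands over a hypersurface which contains $g(\C)$. Integrating with respect to $dt/t$, we get
\[
T_\kappa(r,g)\le\sum_jw_jN^{[\min\{M_j,M\}]}(r,g,D_j)+\eps T(r,g)+h\int_1^rL(t)\frac{dt}t .
\]
Since $L(t)^2\le2\pi tA'(t)$, the Schwarz inequality bounds the last integral by
\[
\Bigl(2\pi\,T(r,g)\log\frac{A(r)}{A(1)}\Bigr)^{1/2}.
\]
Outside a set of finite logarithmic measure we have $A(r)=rT'(r,g)\le T(r,g)^2$, and there this bound is $o(T(r,g))$.
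\end{proof}

\begin{proof}[Proof of Corollary \ref{height}]
Apply (ii) to the complement of small disks about the points of $S$. Its Euler characteristic is $2-2\gamma-\#S$. As the disks shrink, the boundary length tends to zero and the area tends to $\deg f$.
\end{proof}

We now quote four known theorems. In each of them $g$ is a transcendental entire curve which lies in none of the divisors concerned, and $T=T(r,g)$. Each inequality holds, for every $\eps>0$, outside a set of $r$ of finite logarithmic measure.

\medskip\noindent\textbf{(N)} (Nochka \cite{No}). If $H_1,\dots,H_q$ are hyperplanes in general position in $\PP^n$ and $g$ spans a linear subspace of dimension $k$, then
\[
(q-2n+k-1-\eps)T\le\sum_jN^{[k]}(r,g,H_j).
\]

\noindent\textbf{(ES)} (Eremenko and Sodin \cite{ES}; see \cite[Theorem 7]{Er}). If $g$ lies in a projective variety, each point of which is on at most $l$ of the hypersurfaces $D_1,\dots,D_q$, then
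\[
(q-2l-\eps)T\le\sum_jd_j^{-1}N^{[\infty]}(r,g,D_j).
\]

\noindent\textbf{(V)} (Vojta \cite{Vo}). For hyperplanes $H_1,\dots,H_q$ in general position there is a finite union $Y$ of proper linear subspaces such that, if $g(\C)\not\subset Y$, then
\[
(q-n-1-\eps)T\le\sum_jN^{[\infty]}(r,g,H_j).
\]

\noindent\textbf{(Y)} (Yamanoi \cite{Ya}). If $g$ is Zariski dense in an abelian variety $X\subset\PP^n$ and a hypersurface $D$ of degree $d$ cuts a reduced divisor on $X$, then
\[
(d-\eps)T\le N^{[1]}(r,g,D).
\]

\begin{proof}[Proof of Theorem \ref{main}]
We verify (i) with $\kappa\equiv q-2n$, $w_j=1$ and $M_j=n$. Suppose that the transcendental curve $g$ lies in exactly $s$ of the hyperplanes. Their intersection is a projective space of dimension $n-s\ge1$, on which the other $q-s$ hyperplanes are in general position. Apply (N) in this space. The dimension $k$ of the span of $g$ satisfies $1\le k\le n$, and
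\[
(q-s)-2(n-s)+k-1\ge q-2n.
\]
So (i) holds, and (ii) gives (\ref{mainineq}).

It remains to show that $q-2n$ cannot be increased. By general position, the points $a=H_1\cap\dots\cap H_n$ and $b=H_{n+1}\cap\dots\cap H_{2n}$ are distinct and lie on no further $H_j$. Parametrize the line through them by a linear embedding $\phi:\Cb\to\PP^n$ with $\phi(0)=a$ and $\phi(\infty)=b$, and put
\[
f_k(z)=\phi(e^{kz}),\qquad z\in\overline\Delta .
\]
Then $f_k$ omits $H_1,\dots,H_{2n}$, and it meets each of the other hyperplanes in $k/\pi+O(1)$ simple points. Moreover $A(f_k,\overline\Delta)\sim k/\pi$, as in the proof of Lemma \ref{rational}. The derivative of $\phi(e^z)$ has norm $O(e^{-|\operatorname{Re}z|})$, so $L(f_k,\partial\Delta)=O(1)$. Whatever $\delta$ and $h$ are, the right side of (\ref{mainineq}) is therefore at most $(q-2n+o(1))A(f_k,\overline\Delta)$.
\end{proof}

\begin{remark}
The level $n$ in (\ref{mainineq}) cannot be lowered in general. Take $s>2n$ points on a line and $n$ general hyperplanes through each of them. These $q=sn$ hyperplanes are in general position. For the line itself, $A=1$ and $L=\rho^+=0$, while the count at level $n-1$ is at most $s(n-1)<q-2n$.
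\end{remark}

\begin{proof}[Proof of Corollary \ref{three}]
In each case it suffices to verify (i). If $X$ is a subvariety and $g(\C)\not\subset X$, then $g^{-1}(X)$ is discrete. So for $\kappa=c\mathbf 1_X$ only curves in $X$ need to be considered.

(a) Take $\kappa=(q-2l)\mathbf 1_X$, $w_j=1/d_j$ and $M_j=\infty$. Suppose that $g:\C\to X$ lies in exactly $s$ of the $D_j$. Each point of the Zariski closure of $g(\C)$ is on at most $l-s$ of the other $q-s$ hypersurfaces. Now (ES) applies, and $(q-s)-2(l-s)\ge q-2l$.

(b) Take $Y$ from (V), enlarged so as to contain the $H_j$. Put $w_j=1$, $M_j=\infty$ and $\kappa=(q-n-1)\mathbf 1_{\PP^n\setminus U}$. A curve in $Y$ has $T_\kappa=0$, and (V) applies to all other curves.

(c) Take $\kappa=d\,\mathbf 1_X$ and $w_1=M_1=1$. By the Bloch--Ochiai theorem, the Zariski closure of an entire curve in $X$ is a translate of an abelian subvariety. As $X$ is simple, the closure is $X$, and (Y) applies.
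\end{proof}

\begin{proof}[Proof of Corollary \ref{five}]
Take $\delta$ from Theorem \ref{main}, applied with $\eps/2$. We first bound the total multiplicity of the islands over $H_j$. Normalize $d^c$ by $dd^c\log\|x\|=\omega$, and put $u=-\log s_{H_j}$. Let $\varphi$ be a smooth concave function with $\varphi(t)=t$ for $t\le\log(2/\delta)$ which is constant for large $t$. The smooth form
\[
\xi=\omega-dd^c\varphi(u)=(1-\varphi'(u))\,\omega-\varphi''(u)\,du\wedge d^cu
\]
is nonnegative. As a current it equals $[H_j]+dd^c(u-\varphi(u))$, where $[H_j]$ is the current of integration and $u-\varphi(u)$ has compact support in $\{s_{H_j}<\delta\}$. Hence $\int_If^*\xi=m(I)$ for each island $I$ over $H_j$. Stokes' theorem gives
\begin{equation}\label{fft}
\sum_Im(I)\le\int_\Sigma f^*\xi\le A(f,\Sigma)+C_\delta L(f,\partial\Sigma).
\end{equation}

Let $P$ be the number of islands with $1\le m(I)\le n$. For these islands $\langle m\rangle_n\le\frac n{n+1}(m+1)$, and for all the others $\langle m\rangle_n\le\frac n{n+1}m$. By (\ref{mainineq}) and (\ref{fft}),
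\[
\Bigl(q-2n-\frac\eps2\Bigr)A(f,\Sigma)\le\frac n{n+1}\bigl(qA(f,\Sigma)+P\bigr)+h'\bigl(L(f,\partial\Sigma)+\rho^+(\Sigma)\bigr)
\]
with a constant $h'$ independent of $f$ and $\Sigma$. Solving for $P$ gives the assertion.
\end{proof}

\end{document}
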